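\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{propo}[theo]{\bf Proposition}
\newtheorem{lemma}[theo]{\bf Lemma}
\newtheorem{coro}[theo]{\bf Corollary}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\rE}{{\rm E}}
\newcommand{\Prob}{{\rm P}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Matroid intersection from few elements]
{Exact matroid intersection from nearly linearly many elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For two known matroids of rank $r$ and an unknown set of available
elements, we show that a heaviest common independent set can be found
with $r$ times a polylogarithmic number of questions of the form
``name an available element of this subset''. The bound does not depend
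on the size of the ground set.

This determines, up to logarithmic factors, the communication complexity
of matroid intersection when the elements are divided between two
players. It also gives nearly optimal bounds for quantum and for
stochastic probing.
\end{abstract}
\maketitle

\section{Introduction}\noindent
How much must two people say to each other in order to find a maximum
matching, if each holds some of the edges of a bipartite graph? The
question goes back to Hajnal, Maass and Tur\'an \cite{HMT}, and it took
more than thirty years to show that a nearly linear number of bits is
enough. Here we answer the same question for the intersection of two
arbitrary matroids.

Let $M_1$ and $M_2$ be matroids on a finite set $\cE$ whose elements have
weights $w_e\in\{1,\dots,W\}$, and let $r\ge1$ be an upper bound on the
size of a common independent set. All this is known in advance. What is
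not known is the subset $G\subseteq\cE$ of {\em available} elements. A
{\em query} names a set $Q\subseteq\cE$. The answer is an element of
$Q\cap G$, chosen by an adversary, or the information that there is none.
Only queries are counted, and computation is free.

Bipartite matching on $r+r$ vertices is the case of two partition
matroids. For this case the best bound was long of order $r^{3/2}$ (see
\cite{IKLSW,Nisan}), until Blikstad, van den Brand, Efron, Mukhopadhyay
and Nanongkai \cite{BBEMN} reduced it to
$$O(r\log r)\mbox{ queries.}$$
They ask for an edge not covered by the centre of gravity of the
remaining fractional vertex covers. Every answer removes a constant
fraction of a convex body of dimension $2r$.

For general matroids the dual problem has one coordinate for every
element, so each answer adds a dimension and this argument breaks down.
Methods that store few elements are known for finding a
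$(1-\varepsilon)$-approximation, see Quanrud \cite{Q} and Huang and
Kobayashi \cite{HK}, but their cost is polynomial in $1/\varepsilon$.
We have not seen the exact problem posed in print in this generality, and
we know of no earlier bound for it below $r^{3/2}$. Our result is the
following. Throughout the paper, $c$ and $C$ denote positive absolute
constants, not always the same.

\begin{theo}\label{th:main}
There is a deterministic algorithm that finds a common independent subset
of $G$ of maximal weight using
$$O\bigl(r\log^C(2rW)\bigr)$$
queries.
\end{theo}

\noindent
Since the solution may have $r$ elements, each of which has to be seen,
only the logarithmic factor can be improved.

\subsection{Communication and probing}
Our queries are easy to simulate in other models. To {\em probe} an
element is to ask whether it belongs to $G$.

\begin{coro}\label{co:models}
Let $q=r\log^C(2rW)$. A common independent subset of $G$ of maximal
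weight can be found
\begin{enumerate}
\item[(a)] with $O(q\log(2|\cE|))$ bits of deterministic communication,
if $G$ is divided between two players;
\item[(b)] with $O(\sqrt{q|\cE|})$ quantum probes and bounded error;
\item[(c)] with an expected number $O(q/p)$ of ordinary probes, if the
elements are available independently, each with probability at least $p$.
\end{enumerate}
\end{coro}

\noindent
For example, let two players share the edges of a graph on $v$ vertices,
with colours and weights bounded by a polynomial in $v$. They can find a
cheapest spanning tree with distinct colours by exchanging $O(v\log^Cv)$
bits. In a digraph they can find a cheapest union of $j$ arc-disjoint
spanning arborescences with a given root by exchanging $O(jv\log^Cv)$ bits.

All three bounds are tight up to logarithms. Already bipartite matching,
where $|\cE|=r^2$, needs $\Omega(r\log r)$ bits \cite{HMT} and
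$\Omega(r^{3/2})$ quantum probes \cite{Zhang}, and merely finding $r$
available elements in a large ground set takes about $r/p$ probes. For
bipartite matching, (a) and (b) are due to \cite{BBEMN}. In the setting
of (c), approximate solutions were obtained by Maehara and Yamaguchi
\cite{MY}.

The proof retains from \cite{BBEMN} the idea of a shrinking volume, but
uses only the dual coordinates that belong to the current solution. An
element then no longer corresponds to a halfspace, and the centre of
gravity is of no use. The main work, done in Sections \ref{sec:lip} and
\ref{sec:centre}, is to find a substitute for it. We rely on an argument
of Razborov \cite{R} from circuit complexity and on Eldan's stochastic
localization \cite{Eldan}.

\section{Splitting the weights}\label{sec:gap}
\noindent
In this section we express the possible improvement of a given solution
as the minimum of a convex function of at most $r$ variables.

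Write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. A
function $f$ is {\em submodular} if
$f(x\vee x')+f(x\wedge x')\le f(x)+f(x')$. Following Murota \cite{Murota},
but with a normalization that suits us, we call $N:\R^V\to[0,\infty]$
{\em L-convex} if it is convex, submodular, and unchanged when the same
constant is added to all coordinates.

For a nonnegative vector $x$, the greedy algorithm shows that the largest
$x$-weight of an independent set of $M_i$ is
$$f_i(x)=\int_0^\infty \rk_i\{e: x_e>t\}\,dt .$$
A vector defined on part of $\cE$ is always extended by zeros. The
function $f_i$ is convex, nondecreasing and submodular, and it grows by
at most $\varepsilon$ when one coordinate grows by $\varepsilon$. Let
$\opt(F)$ be the maximal weight of a common independent subset of $F$.
The weight splitting theorem of Edmonds \cite{Edmonds} and Frank
\cite{Frank} states that
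\begin{equation}\label{eq:split}
\opt(F)=\min_{0\le x\le w}\ \bigl(f_1(x)+f_2(w-x)\bigr),
\end{equation}
where $x$ and $w$ are regarded as vectors on $F$.

Fix a common independent set $I$ and let $\Omega=\prod_{i\in I}[0,w_i]$.
For $A\subseteq\cE-I$ and $y\in\Omega$ define the {\em gap function}
$$g_A(y)=\min_{z\in\R^A,\ 0\le z\le w}\
\bigl(f_1(y,z)+f_2(w-y,w-z)\bigr)-w(I).$$
Since $I$ is independent, $g_A(y)$ is the minimum of the sum of the two
nonnegative quantities
$$R_1(z)=f_1(y,z)-f_1(y),\qquad R_2(z)=f_2(w-y,w-z)-f_2(w-y).$$

\begin{lemma}\label{lm:gap}
The gap functions have the following properties.
\begin{enumerate}
\item[(i)] $g_A$ is nonnegative, convex and $1$-Lipschitz for the
$\ell_1$-norm, and $\min g_A=\opt(I\cup A)-w(I)$.
\item[(ii)] $g_A\le g_{A\cup A'}\le g_A+g_{A'}$ for disjoint $A$ and $A'$.
\item[(iii)] Let $V=I\cup\{0\}$. The function on $\R^V$ that equals
$g_A((y_i-y_0)_{i\in I})$ when the argument lies in $\Omega$, and
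$\infty$ otherwise, is L-convex.
\end{enumerate}
\end{lemma}
\begin{proof}
Minimizing over some of the variables preserves convexity. Raising $y_i$
by $\varepsilon$ raises $f_1$ and lowers $f_2$, each by at most
$\varepsilon$. Together with (\ref{eq:split}) this gives (i). The two
inequalities in (ii) follow from the monotonicity and the submodularity
of $f_1$ and $f_2$, respectively.

For (iii), consider
$$\tilde f_i(x,x_0)=f_i(x-x_0)=\int_{x_0}^\infty\rk_i\{e:x_e>t\}\,dt$$
on the set where all $x_e\ge x_0$. Take two points with $x_0\le x_0'$.
For $t\ge x_0'$ the submodular inequality holds for the integrands. For
$x_0\le t<x_0'$ only $x$ and $x\wedge x'$ contribute, and they have the
same level set. Hence $\tilde f_i$ is submodular, and so is
$\tilde f_1(x,x_0)+\tilde f_2(w-x,-x_0)$ on the lattice defined by
$0\le x_e-x_0\le w_e$ for $e\in I\cup A$. Minimizing over the coordinates
in $A$ preserves submodularity.
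\end{proof}

\noindent
Let $H\subseteq\cE-I$ be the set of elements seen so far, and let
$$\gamma_e(y)=g_{H\cup\{e\}}(y)-g_H(y)\ge0$$
be the gain from one more element. Several new elements may gain much
more together than they do one at a time. The next lemma limits this
effect.

\begin{lemma}\label{lm:local}
For every $A\subseteq\cE-I$ and $y\in\Omega$,
$$g_A(y)\le 3g_H(y)+3\sum_{e\in A}\gamma_e(y).$$
\end{lemma}
\begin{proof}
Put $g=g_H(y)$ and $\gamma=\sum_{e\in A}\gamma_e(y)$. By Lemma
\ref{lm:gap}(ii) it suffices to prove $g_A(y)\le2g+3\gamma$ for nonempty
$A$ disjoint from $H$.

For $e\in A$, let $(z^e,\zeta_e)\in\R^H\times\R$ attain the minimum that
defines $g_{H\cup\{e\}}(y)$. Let $d_{1,e}$ and $d_{2,e}$ be the amounts by
which $f_1$ and $f_2$ drop at this point when $e$ is deleted. Then
$$R_1(z^e)+R_2(z^e)+d_{1,e}+d_{2,e}=g+\gamma_e(y).$$
The function $\Phi=R_1+R_2-g$ of the coordinates in $H$ is nonnegative,
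so both $\Phi(z^e)$ and $d_{1,e}+d_{2,e}$ are at most $\gamma_e(y)$. As
$\Phi$ is also submodular, it is at most $\gamma$ at the two points
$z^+=\bigvee_e z^e$ and $z^-=\bigwedge_e z^e$.

Now insert the coordinates $\zeta_e$ one by one into $(y,z^+)$. Since
$z^+\ge z^e$, submodularity shows that inserting $\zeta_e$ raises $f_1$
by at most $d_{1,e}$. Therefore
$$f_1(y,\zeta)-f_1(y)\le f_1(y,z^+,\zeta)-f_1(y)
\le R_1(z^+)+\sum_e d_{1,e}\le g+\gamma+\sum_e d_{1,e}.$$
The same argument with $w-z^-$ gives
$f_2(w-y,w-\zeta)-f_2(w-y)\le g+\gamma+\sum_e d_{2,e}$. The sum of the
two left-hand sides is at least $g_A(y)$.
\end{proof}

\section{Lipschitz perturbations}\label{sec:lip}
\noindent
We now show that an L-convex function which is small in a few directions
is small in every direction that is Lipschitz with respect to them. The
Boolean ancestor of this statement is Razborov's theorem \cite{R} that a
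submodular complexity measure on functions of $m$ bits is $O(m)$. Lemma
\ref{lm:signs} is his argument, adapted to real vectors.

In this section $N$ is L-convex on $\R^V$, where $2\le|V|<\infty$. Any
list of vectors can be sorted in all coordinates at once by repeatedly
replacing a pair $x,x'$ by $x\wedge x',x\vee x'$. This does not increase
the sum of the values of $N$. In particular, the value of $N$ at the
coordinatewise maximum, minimum or median of a list is at most its sum
over the list.

For $s>0$ let $T_s(x)=\dist(x,4s{\mathbb Z})-s$. We apply this sawtooth
function to vectors coordinate by coordinate.

\begin{lemma}\label{lm:saw}
If $N(a),N(-a)\le\rho$, then $N(T_s(a))+N(-T_s(a))\le2\rho$.
\end{lemma}
\begin{proof}
Sort the $4J+2$ vectors $\pm a+4sj$, $|j|\le J$, and put
$\tau=\dist(a,4s{\mathbb Z})$. In each coordinate the sorted list is
symmetric about zero. Apart from a number of terms at the ends that is
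bounded as $J\to\infty$, it reads
$$\dots,\ -4s+\tau,\ -\tau,\ \tau,\ 4s-\tau,\ 4s+\tau,\ \dots$$
Hence $(2J-O(1))(N(\tau)+N(-\tau))\le(4J+2)\rho$. Let $J\to\infty$.
\end{proof}

\begin{lemma}\label{lm:signs}
Let $b^1,\dots,b^m\in\R^V$, $m\ge1$, satisfy $N(b^j)+N(-b^j)\le2\rho$.
Let $\beta>0$, and let $V'\subseteq V$ be a set on which all
$|b^j|\ge\beta$. Suppose that $\chi:V'\to[-\beta,\beta]$ depends only on
the signs of $b^1,\dots,b^m$. Then $\chi$ extends to a vector $F\in\R^V$
with $N(F)\le4(m+1)\rho$.
\end{lemma}
\begin{proof}
We build random vectors $F_0,\dots,F_m$. Let $F_0$ be the constant
$\pm\beta$ with a fair sign, so $N(F_0)=N(0)\le\rho$. Given independent
copies $F,F'$ of $F_{j-1}$, write $b=b^j$ and let $F_j$ be one of
$$(b\wedge F)\vee((-b)\wedge F')\qquad\mbox{and}\qquad
((-b)\vee F)\wedge(b\vee F'),$$
chosen by a fair coin. On $V'$ both expressions equal $F$ where $b>0$ and
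$F'$ where $b<0$. By induction, $F_m$ equals $\pm\beta$ on $V'$, with an
independent fair sign for each sign pattern of $b^1,\dots,b^m$. As $F$
and $F'$ have the same distribution,
\begin{eqnarray*}
\rE N(F_j)&\le&\tfrac12\rE\bigl(N(b\wedge F)+N(b\vee F)
+N((-b)\wedge F)+N((-b)\vee F)\bigr)\\
&\le&\rE N(F_{j-1})+\rho .
\end{eqnarray*}
Thus for every assignment $\epsilon$ of signs to the patterns we can pick
a vector $F^\epsilon$, equal to $\beta\epsilon$ on $V'$, in such a way
that the average of $N(F^\epsilon)$ is at most $(m+1)\rho$.

For a given sign assignment $\eta$, the vector
$(F^{\epsilon}\wedge F^{\epsilon\eta})\vee
(F^{-\epsilon}\wedge F^{-\epsilon\eta})$
equals $\beta\eta$ on $V'$, whatever $\epsilon$ is. Averaging over
$\epsilon$, we find one for which $N$ is at most $4(m+1)\rho$. A general
$\chi$ is a convex combination of the functions $\beta\eta$.
\end{proof}

\noindent
It remains to combine all scales, which we do by the familiar device of a
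randomly shifted grid.

\begin{propo}\label{pr:lip}
Let $a^1,\dots,a^p\in\R^V$ satisfy $N(\pm a^j)\le\rho$, and put
$d(u,v)=\max_j|a^j_u-a^j_v|$. Suppose that $s_0\le d(u,v)<2^\ell s_0$ for
all $u\ne v$, where $s_0>0$ and $\ell$ is a positive integer. If
$$|h_u-h_v|\le\frac{d(u,v)}{16p\ell^2}\qquad\mbox{for all }u,v\in V,$$
then $N(h)\le Cp\ell\rho\ln|V|$.
\end{propo}
\begin{proof}
Put $s_i=2^is_0$ and $\kappa=1/(8p\ell)$. Let $x^j=a^j-\theta_j$, where
the constants $\theta_j$ are independent and uniform in $[0,s_\ell]$.
For $0\le i<\ell$, let $\cP_i$ be the partition of $V$ according to the
integers $\lfloor x^j_u/s_i\rfloor$, $j\le p$, and let $\cP_\ell=\{V\}$.
These partitions are nested, and the parts of $\cP_i$ have diameter less
than $s_i$. In particular $\cP_0$ consists of singletons. Call $u$
{\em padded} if $\dist(x^j_u,s_i{\mathbb Z})\ge\kappa s_i$ for all $j$
and all $i<\ell$. Each $u$ is padded with probability at least
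$1-2\kappa p\ell=3/4$.

Both $T_s(x)$ and $T_s(x-s)$ have absolute value at least
$\dist(x,s{\mathbb Z})$, and for $x\notin s{\mathbb Z}$ their two signs
encode $\lfloor x/s\rfloor$ modulo $4$. Fix $i<\ell$ and consider the at
most $2p\ell$ vectors
$$T_s(x^j),\quad T_s(x^j-s)\qquad(j\le p,\ s=s_i,\dots,s_{\ell-1}).$$
At padded points they have absolute value at least $\kappa s_i$. Two
padded points give them the same signs if and only if they lie in the
same part of $\cP_i$. Indeed, within a part at one level the integers at
the next finer level differ by at most $2$, so there they are determined
by their residues modulo $4$.

Choose a representative of every part, and let $h^i_u$ be the value of
$h$ at the representative of the part of $\cP_i$ containing $u$. Then
$h^0=h$, the vector $h^\ell$ is constant, and $h^i-h^{i+1}$ is constant
on the parts of $\cP_i$ and bounded by $2s_i/(16p\ell^2)=\kappa s_i/\ell$.
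By Lemmas \ref{lm:saw} and \ref{lm:signs}, some vector with
$N\le12p\ell\rho$ agrees with $\ell(h^i-h^{i+1})$ at all padded points.
Averaging over $i$ and adding $h^\ell$, we get a vector with
$N\le12p\ell\rho$ that agrees with $h$ at all padded points.

Repeat this for $m$ independent shifts, where $m$ is the least odd
integer above $8\ln|V|$. By Hoeffding's inequality, a given point is
padded less than half of the time with probability at most
$e^{-m/8}<1/|V|$. So for some choice of shifts the median of the $m$
vectors is $h$ itself, and $N(h)\le12mp\ell\rho$.
\end{proof}

\section{A common centre for many samples}\label{sec:centre}
\noindent
Suppose that each of a number of elements has a negligible gain at most
points of $\Omega$. Our aim is a single point that serves all of them. We
will obtain it as a slightly blurred average of random samples.

From now on $n=\max(rW,n_0)$, where $n_0$ is a sufficiently large
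absolute constant. We use three known facts about log-concave random
vectors.

First, linear images of such vectors are log-concave \cite{Prekopa}, and
a real log-concave variable $X$ with mean $0$ and variance $\sigma^2$
satisfies \cite{Borell}
\begin{equation}\label{eq:borell}
\Prob(|X|>s\sigma)\le2e^{-s/C}\qquad(s>0).
\end{equation}

Second, let $X$ be log-concave in $\R^d$ with mean $0$ and identity
covariance, let $B$ be an independent Brownian motion, and put
$\vartheta_s=sX+B_s$. Given this process up to time $s$, the density of
$X$ is the original one multiplied by $\exp(\vartheta_s\cdot x-s|x|^2/2)$
and normalized. This is Eldan's localization \cite{Eldan}. By the
Brascamp--Lieb inequality \cite{BL}, the conditional covariance matrix
$A_s$ has operator norm $\|A_s\|\le1/s$.

Third, Klartag and Lehec \cite{KL} (see also \cite{KL2}) proved that
there is an absolute constant $C_0\ge1$ such that
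\begin{equation}\label{eq:KL}
\Prob(\|A_s\|\ge2)\le e^{-1/(C_0s)}\qquad\mbox{for }
0<s\le(C_0\ln 2d)^{-C_0}.
\end{equation}

We fix the parameters
$$t=(\ln n)^{-C_0-4},\qquad k=2\lceil t^{-1}\ln^8n\rceil,\qquad
\alpha=\frac1{6k}.$$
The next lemma says that a rare event stays rare after a noisy
observation.

\begin{lemma}\label{lm:rare}
Let $X$ have a log-concave density on $\R^d$, $1\le d\le n$, and let
$\Gamma$ be an independent centred Gaussian vector with the same
covariance. If $\Prob(X\in F)\le\alpha$, then
$$\Prob\bigl(X\in F\mid X+\Gamma/\sqrt t\,\bigr)\le e\alpha$$
with probability at least $1-n^{-4}$.
\end{lemma}
\begin{proof}
After an affine map $X$ has mean $0$ and identity covariance, and the
observation may be taken to be $\vartheta_t/t$. Enlarging $F$, we may
assume $\Prob(X\in F)=\alpha$. The martingale
$\mu_s=\Prob(X\in F\mid\vartheta_s)$ satisfies the usual filtering equation
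$$d\mu_s=v_s\cdot dB'_s,\qquad
v_s=\operatorname{Cov}(X,1_F(X)\mid\vartheta_s),$$
where $B'$ is a Brownian motion. Applying (\ref{eq:borell}) to the
conditional law of $X$ in the direction of $v_s$ gives
\begin{equation}\label{eq:v}
|v_s|\le C\|A_s\|^{1/2}\mu_s\ln(e/\mu_s).
\end{equation}
By (\ref{eq:KL}) and $\|A_s\|\le1/s$,
$$\rE\int_0^t\|A_s\|\,1_{\{\|A_s\|\ge2\}}\,ds
\le\int_0^t s^{-1}e^{-1/(C_0s)}\,ds\le tn^{-5}.$$
Hence $\int_0^t\|A_s\|\,ds<3t$ with probability at least $1-n^{-5}$.

Stop the process at time $t$, or earlier if $|\ln(\mu_s/\alpha)|$ reaches
$1$ or the integral of $\|A_s\|$ reaches $3t$. By It\^o's formula,
$\ln(\mu_s/\alpha)=L_s-\frac12[L]_s$ for a continuous martingale $L$
starting at $0$. Up to the stopping time, (\ref{eq:v}) gives
$$[L]_s\le Ct\ln^2(e^2/\alpha)\le C/\ln^2n\le1 .$$
So $|\ln(\mu_s/\alpha)|$ can reach $1$ only if $|L_s|$ reaches $1/2$.
By the exponential martingale inequality this has probability at most
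$2e^{-c\ln^2n}\le n^{-5}$.
\end{proof}

\noindent
Return to the sets $I$ and $H$ of Section \ref{sec:gap}, and let
$0<\lambda\le n^3-1$. Let $Y$ be a random point of $\Omega$ with density
proportional to $e^{-\lambda g_H}$, which is log-concave by Lemma
\ref{lm:gap}. We call an element $e\in\cE-I$ {\em useful} if
$$\Prob\bigl(\gamma_e(Y)\ge1/\lambda\bigr)>\alpha .$$
No element of $H$ is useful. We shall twice need the elementary bound
\begin{equation}\label{eq:interval}
\frac1b\int_0^b e^{-\lambda|x-x_0|}\,dx\ge\frac{1-e^{-\lambda b}}{\lambda b}
\ge\frac1{1+\lambda b}\qquad(0\le x_0\le b).
\end{equation}

\begin{propo}\label{pr:centre}
If $A\subseteq\cE-I$ has at most $r$ elements and none of them is useful,
then
$$\opt(I\cup A)-w(I)\le C\ln^4n\,\Bigl(\rE g_H(Y)+\frac r\lambda\Bigr).$$
\end{propo}
\begin{proof}
If $I$ is empty, then $\Omega$ is a point and Lemma \ref{lm:local}
suffices. Otherwise let $V=I\cup\{0\}$, and give all vectors on $I$ the
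value $0$ at the extra coordinate.

A {\em batch} consists of $k$ copies $Y^1,\dots,Y^k$ of $Y$, a centred
Gaussian vector $\Gamma$ with the covariance of $Y$, and fair signs
$\epsilon_{ij}$ for $i\le k/2$ and $j\le p=\lceil100\ln n\rceil$, all
independent. Put
$$\bar Y=\frac1k\sum_{i=1}^kY^i,\qquad
a^j=\frac1k\sum_{i=1}^{k/2}\epsilon_{ij}(Y^{2i}-Y^{2i-1}),\qquad
h=\frac{\Gamma}{k\sqrt t}.$$
The {\em centre} of the batch is $U=\bar Y+h$. Call the batch
{\em regular} if the $a^j$ and $h$ satisfy the two conditions on $d(u,v)$
in Proposition \ref{pr:lip}, with $s_0=n^{-5}$ and
$\ell=\lceil6\log_2n\rceil+1$.

First we show that a batch is regular with probability at least
$1-n^{-5}$. Fix $u\ne v$ in $V$ and let $\sigma^2$ be the variance of
$Y_u-Y_v$. By (\ref{eq:interval}) and the Lipschitz property of $g_H$,
each coordinate of $Y$ in $I$ has density at most $1+\lambda$ given the
others. Hence $\sigma\ge n^{-4}$. By (\ref{eq:borell}) and the
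Paley--Zygmund inequality, each of the independent numbers
$$D_i=(Y^{2i}_u-Y^{2i}_v)-(Y^{2i-1}_u-Y^{2i-1}_v)$$
has $|D_i|\ge\sigma$ with probability at least $c$. So
$\sum D_i^2\ge ck\sigma^2$ except with probability $e^{-ck}$. Given such
$D_i$, the Paley--Zygmund inequality for the signs gives
$|a^j_u-a^j_v|\ge c\sigma/\sqrt k$ with probability at least $1/12$,
independently for each $j$. Together with the Gaussian tail bound, this
shows that except with probability $O(n^{-8})$,
$$d(u,v)\ge\frac{c\sigma}{\sqrt k}\ge n^{-5},\qquad
|h_u-h_v|\le\frac{4\sigma\sqrt{\ln n}}{k\sqrt t}
\le\frac{C\,d(u,v)}{(\ln n)^{7/2}} .$$
We always have $d(u,v)\le W\le n$. Since $p\ell^2=O(\ln^3n)$ and there
are at most $n^2$ pairs, the claim follows.

Say that a batch {\em serves} $e$ if $\gamma_e(Y^i)<1/\lambda$ for all
$i$. Next we show that a regular batch serving every element of a set
$A'\subseteq A$ has $U\in\Omega$ and
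\begin{equation}\label{eq:batch}
g_{A'}(U)\le C\rho\ln^3n,\qquad\mbox{where }
\rho=\frac6k\sum_{i=1}^kg_H(Y^i)+\frac{6r}\lambda .
\end{equation}
Lemma \ref{lm:local} gives $g_{A'}(Y^i)\le3g_H(Y^i)+3r/\lambda$. Each of
the points $\bar Y\pm a^j$ is the average of half of the $Y^i$, so
$g_{A'}(\bar Y\pm a^j)\le\rho$ by convexity. Now apply Proposition
\ref{pr:lip} to the function of Lemma \ref{lm:gap}(iii) for $A'$,
translated by $\bar Y$.

Then we show that knowing the centre does not spoil the chance of being
served. Fix $e\in A$ and let $F=\{\gamma_e\ge1/\lambda\}$. The centre is
a function of $Y^1+\Gamma/\sqrt t$ and of the independent vectors
$Y^2,\dots,Y^k$. Hence $\Prob(Y^1\in F\mid U)=\rE(\mu\mid U)$, where
$\mu=\Prob(Y^1\in F\mid Y^1+\Gamma/\sqrt t)$. By Lemma \ref{lm:rare} and
Markov's inequality, this is at most $3\alpha$ except with probability
$n^{-2}$. By symmetry the same holds for every $Y^i$. So with probability
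at least $1-1/n$,
\begin{equation}\label{eq:serve}
\Prob(\mbox{the batch serves }e\mid U)\ge1-3k\alpha=\tfrac12
\qquad\mbox{for all }e\in A.
\end{equation}

Finally, draw $U$ and then draw $m=\lceil2\log_2n\rceil$ batches
independently from the conditional distribution given $U$. They all have
the same centre, and each of them, taken alone, has the distribution of
an ordinary batch. By (\ref{eq:serve}), the probability that some element
of $A$ is served by none of them is at most $1/n+r2^{-m}\le2/n$. The
probability that one of them is not regular is at most $mn^{-5}$. The
probability that the sum of their values of $\rho$ exceeds
$12m(\rE g_H(Y)+r/\lambda)$ is at most $1/2$. Choose an outcome that
avoids all three events, and partition $A$ into $m$ classes, each served
by one batch. Lemma \ref{lm:gap}(ii) and (\ref{eq:batch}) give
$$g_A(U)\le C\ln^4n\,\bigl(\rE g_H(Y)+r/\lambda\bigr),$$
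and Lemma \ref{lm:gap}(i) finishes the proof.
\end{proof}

\section{The algorithm}\label{sec:alg}
\noindent
The algorithm keeps asking for a useful element. It works in phases, each
of which is given a common independent set $I\subseteq G$ and a number
$\delta\ge1$. Put
$$K=\ln^5n,\qquad\lambda=\frac{4Kr\ln n}{\delta},$$
and note that $1+\lambda W\le n^3$. A phase starts with $H=\emptyset$ and
repeats the following two steps.
\begin{enumerate}
\item[1.] If $\opt(I\cup H)>w(I)+\delta/K$, replace $I$ by an optimal
subset of $I\cup H$ and end the phase.
\item[2.] Query the set of all useful elements. If an element is
returned, add it to $H$. If not, end the phase.
\end{enumerate}
Whether an element is useful depends only on $I$, $H$ and the data known
in advance, so the query in step 2 can be made.

\begin{lemma}\label{lm:phase}
A phase makes at most $1+16\alpha^{-1}r\ln n$ queries. If it ends in
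step~2, then $\opt(G)-w(I)<\delta$.
\end{lemma}
\begin{proof}
Let $Z_H\le1$ be the average of $e^{-\lambda g_H}$ over $\Omega$.
Whenever step 2 is reached, $\min g_H\le\delta/K$ by Lemma
\ref{lm:gap}(i). The Lipschitz property and (\ref{eq:interval}) then give
\begin{equation}\label{eq:volume}
-\ln Z_H\le\lambda\delta/K+r\ln(1+\lambda W)\le8r\ln n .
\end{equation}
Adding a useful element to $H$ multiplies $Z_H$ by
$\rE\exp(-\lambda\gamma_e(Y))\le1-\alpha/2$. This proves the first
statement.

The relative entropy of $Y$ with respect to the uniform distribution is
$-\lambda\rE g_H(Y)-\ln Z_H$. It is nonnegative, so (\ref{eq:volume})
gives $\rE g_H(Y)\le2\delta/K$. We also have $r/\lambda\le\delta/K$. If
$G$ contains no useful element, apply Proposition \ref{pr:centre} to
$A=I^*-I$, where $I^*$ is an optimal subset of $G$. We get
$$\opt(G)-w(I)\le C\ln^4n\cdot\frac{3\delta}K<\delta .\qedhere$$
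\end{proof}

\noindent
We can now prove Theorem \ref{th:main}. Start with $I=\emptyset$ and let
$\delta$ be the largest power of two not exceeding $rW$. Run phases until
one ends in step 2, then halve $\delta$ and continue. By Lemma
\ref{lm:phase}, we always have $\opt(G)-w(I)<2\delta$, so each value of
$\delta$ is used in at most $2K+1$ phases. When a phase with $\delta=1$
ends in step 2, the set $I$ is optimal, because the weights are integers.
The total number of queries is
$$O\bigl(\ln n\cdot K\cdot\alpha^{-1}r\ln n\bigr)
=O\bigl(r(\ln n)^{C_0+19}\bigr).$$

\subsection{Other models}
For part (a) of Corollary \ref{co:models}, both players run the
algorithm. To answer a query, each of them announces an element of $Q$
from his or her own share, or says that there is none.

For the other two parts, answer a query with an element already known to
be available if $Q$ contains one. Otherwise probe the unprobed elements
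of $Q$ in a fixed order until one is found in $G$. The result is a
decision tree of depth at most $|\cE|$ with $O(q)$ positive answers on
every branch. Lin and Lin \cite{LL} proved that a decision tree of depth
$T$, whose answers can be guessed with at most $S$ mistakes, can be
evaluated with bounded error using $O(\sqrt{TS})$ quantum queries. Always
guessing ``no'' gives (b), as in \cite{BBEMN}. In the setting of (c),
each probe is positive with probability at least $p$ given the past, so
$p$ times the expected number of probes is $O(q)$.

\section{Conclusion}
\noindent
We have shown that, up to logarithmic factors, solving a weighted matroid
intersection problem requires seeing no more elements than a solution can
contain. What does the method leave open?

The power of the logarithm is large, whereas a single logarithm is enough
for bipartite matching. Most of the loss occurs in Section
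\ref{sec:centre}, and we see no reason to think that it is necessary. The
algorithm also makes free use of the two matroids when it decides which
elements are useful. It therefore says nothing about running time or
about the number of calls to a rank oracle.

Finally, everything rests on the convex dual (\ref{eq:split}). For
matching in general graphs, a quantum bound like that of Corollary
\ref{co:models}(b) was recently obtained by Lu, Ren, Liu and Tang
\cite{LRLT}. For linear matroid parity we know of no counterpart to the
gap function, and we do not know whether nearly linearly many queries
suffice.

\end{document}
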